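# Soliton resolution for the radial energy-critical wave equation without an a priori bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study radial finite energy solutions of the focusing energy-critical wave equation in dimensions $D\ge4$, with no hypothesis on their size. We prove that global solutions are bounded in the energy space, and that at a finite blow-up time the energy norm either stays bounded or tends to infinity. Consequently every solution, other than a type I blow-up, splits continuously in time into ground states and radiation. We also show that a sharp pointwise threshold separates the two types of blow-up.

## 1. Introduction

### 1.1. Setting of the problem

Let $D\ge4$. We consider real-valued radial solutions of
$$\partial_t^2u-\Delta u=|u|^{\frac4{D-2}}u,\qquad x\in\mathbb R^D. \tag{1.1}$$
We write $r=|x|$ and $\boldsymbol u=(u,\partial_tu)$, and let $\mathcal E$ be the radial subspace of $\dot H^1\times L^2$. Set
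$$k:=\frac{D-2}2,\qquad q:=\frac{2D}{D-2},\qquad \kappa:=\big(k(k+1)\big)^{k/2}.$$

Each datum in $\mathcal E$ generates a maximal solution $\boldsymbol u\in C([0,T_+);\mathcal E)$, see [2, 14]. The energy is conserved and the speed of propagation is finite. If $T_+<\infty$, then $u\notin L^{2(D+1)/(D-2)}([0,T_+)\times\mathbb R^D)$.

Two explicit solutions play a role. The first is $\kappa(T-t)^{-k}$, which does not depend on $x$. The second is the ground state
$$W(r)=\Big(1+\frac{r^2}{D(D-2)}\Big)^{-k},\qquad \boldsymbol W_\lambda:=\big(\lambda^{-k}W(\cdot/\lambda),0\big).$$

We say that $\boldsymbol u$ *resolves* if there are an integer $N\ge0$, signs $\iota_j\in\{-1,1\}$ and continuous positive functions $\lambda_j(t)$ such that
$$\Big\|\boldsymbol u(t)-\boldsymbol u^*(t)-\sum_{j=1}^N\iota_j\boldsymbol W_{\lambda_j(t)}\Big\|_{\mathcal E}+\sum_{j=1}^N\frac{\lambda_j(t)}{\lambda_{j+1}(t)}\to0\quad\text{as }t\to T_+ .$$
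When $T_+=\infty$, $\boldsymbol u^*$ is a finite energy free wave and $\lambda_{N+1}=t$. When $T_+<\infty$, $\boldsymbol u^*$ is a fixed element of $\mathcal E$, $N\ge1$ and $\lambda_{N+1}=T_+-t$.

**Theorem A** (Jendrej and Lawrie [12, Theorem 1]). *Let $D\ge4$. If $\limsup_{t\to T_+}\|\boldsymbol u(t)\|_{\mathcal E}<\infty$, then $\boldsymbol u$ resolves.*

The energy does not control the norm. Theorem A therefore says nothing about a global solution whose norm is unbounded, or about a blow-up solution whose norm is bounded only along a sequence of times. We show that neither exists.

### 1.2. Statement of the results

**Theorem 1** (Unconditional soliton resolution). *Let $D\ge4$ and let $\boldsymbol u$ be any radial finite energy solution of (1.1). Exactly one of the following holds.*

- (Global solution) *$T_+=\infty$, $\sup_{t\ge0}\|\boldsymbol u(t)\|_{\mathcal E}<\infty$, and $\boldsymbol u$ resolves.*
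- (Type II blow-up) *$T_+<\infty$, $\sup_{0\le t<T_+}\|\boldsymbol u(t)\|_{\mathcal E}<\infty$, and $\boldsymbol u$ resolves.*
- (Type I blow-up) *$T_+<\infty$ and $\lim_{t\to T_+}\|\boldsymbol u(t)\|_{\mathcal E}=\infty$.*

The type of a blow-up can be read from the amplitude of $u$ outside the backward light cone. If $T_+<\infty$, define
$$\mathfrak m(u):=\limsup_{t\to T_+}\ (T_+-t)^k\sup_{r\ge T_+-t}|u(t,r)|\in[0,\infty].$$

**Theorem 2** (Sharp threshold). *Let $D\ge4$ and $T_+<\infty$. Then $\mathfrak m(u)=0$ if the blow-up is of type II, and $\mathfrak m(u)\ge\kappa$ if it is of type I. In particular, $\boldsymbol u$ resolves as soon as $\mathfrak m(u)<\kappa$. There are type I solutions with $\mathfrak m(u)=\kappa$.*

**Remark 1.1.** The trichotomy of Theorem 1 is due to Duyckaerts, Kenig and Merle [9] for $D=3$, and to Duyckaerts, Kenig, Martel and Merle [8, Theorem 4] for $D=4$. Both proofs use the fact that small non-radiative solutions outside a cone are stationary, which is false for $D\ge5$, see [5].

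In higher dimensions the resolution was obtained under the boundedness hypothesis: in [10] for odd $D$, in [4] for $D=6$, and in [12] for all $D\ge4$. The recent paper [1] lists the case of unbounded trajectories as open. To our knowledge, Theorem 1 is new for every $D\ge5$ and Theorem 2 for every $D\ge4$.

**Remark 1.2.** One expects type I solutions to admit a decomposition of their own in self-similar variables, see the introduction of [10]. We do not prove this. Our only information about them is that their norm tends to infinity and that $\mathfrak m(u)\ge\kappa$.

Radial symmetry is essential to our method. Without it, a sequential resolution of bounded solutions is known for $D=3,4,5$ [7], and Chen, Holmer and Shen [3] give a counterexample to resolution with fixed profiles for $D=5$.

### 1.3. Summary of the proof

We prove that the solution is bounded, and use Theorem A only at the very end. Profile decompositions are not available without a bound on the norm. We work instead with $\psi=r^ku$, as in [6, 13], and treat the equation as a one-dimensional one.

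**Step 1: Exchanging $t$ and $r$.** This is a classical device for waves in one space dimension. Here it makes the nonlinearity defocusing. The virial identity then becomes an energy inequality which controls large solutions as $r$ decreases (Lemma 2.1).

**Step 2: Rigidity.** We classify the non-radiative solutions on $\mathbb R\times(0,\infty)$ which are uniformly small for large $r$ and satisfy a sign condition at $r=0$. They are stationary (Theorem 3.1). No finiteness of the energy is assumed.

The reduction of soliton resolution to such a statement comes from [9, 10], and the linear modes that appear, including a resonance in even dimensions, are known from [5, 15]. Our proof uses neither modulation nor exterior energy bounds. We subtract the energy from the monotone quantity associated with the normals to hyperboloids, which is familiar from wave maps [20]. We do this for a forward and a backward cone with distant vertices, and add the results. The leading terms cancel and leave a bound on $\partial_t\psi$.

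**Step 3: The self-similar region.** We show that $\psi\to0$ in this region and extract two radiation profiles in $L^2$. For bounded solutions this is contained in [6, 13], which adapt arguments from equivariant wave maps [19]. In place of boundedness we use an averaged estimate. It is a version of Levine's argument [16], already used for global solutions in [9], written with test functions as in [17].

**Step 4: Extraction of the bubbles.** We find the bubbles one at a time, from the largest to the smallest, each of them for all times. A selection of points in the spirit of the doubling lemma [18] produces limits to which Step 2 applies. The averaged estimate bounds the number of bubbles, and the energy then bounds the norm.

### 1.4. Notational conventions

Constants depend only on $D$ in Sections 2 and 3, unless otherwise indicated. Afterwards they may depend on the solution. We write $A_n\ll B_n$ if $A_n/B_n\to0$, and $\nabla=(\partial_t,\partial_r)$. Finally,
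$$\Sigma:=\{(t,r):r>0,\ |t|\le4r\},\qquad \Sigma_R:=\Sigma\cap\{r\ge R\},\qquad M:=k^2+1 .$$

## 2. Preliminaries

### 2.1. The one-dimensional formulation

The function $\psi=r^ku$ satisfies
$$\psi_{tt}-\psi_{rr}-\frac1r\psi_r+\frac{F'(\psi)}{r^2}=0,\qquad F(\psi):=\frac{k^2}2\psi^2-\frac1q|\psi|^q. \tag{2.1}$$
This equation is invariant under $\psi\mapsto\psi(t_0+\lambda t,\lambda r)$. The function $F$ is bounded above, and $F(\psi)\gtrsim_{\kappa'}\psi^2$ for $|\psi|\le\kappa'<\kappa$.

Put $Q:=r^kW$. It increases from $0$ to $\kappa$ and then decreases to $0$. In the variable $\log r$ the stationary equation reads $\psi''=F'(\psi)$. Its solutions with $r^2\psi_r^2=2F(\psi)$ are $0$ and $\pm Q(r/\lambda)$.

Let $w:=r^{1/2}\psi$, $a_\pm:=w_t\pm w_r$ and $g(\psi):=\frac14\psi-F'(\psi)$. Then
$$w_{tt}-w_{rr}=(\partial_t\mp\partial_r)a_\pm=r^{-3/2}g(\psi). \tag{2.2}$$

For $u$ we use the local norms
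$$\|\boldsymbol u(t)\|_{\mathcal E(a,b)}^2:=\int_a^b\big(\psi_t^2+\psi_r^2+r^{-2}\psi^2\big)\,r\,dr .$$
For $(a,b)=(0,\infty)$ this is equivalent to the norm of $\mathcal E$. We have the elementary bound
$$\sup_{(a,b)}\psi^2\lesssim\int_a^b\big(\psi_r^2+r^{-2}\psi^2\big)\,r\,dr\qquad\text{if }b\ge2a. \tag{2.3}$$
Thus, for a finite energy solution, $\psi$ is continuous. On compact time intervals it is bounded and tends to $0$ uniformly as $r\to0$ and as $r\to\infty$.

Define
$$e:=\frac{\psi_t^2+\psi_r^2}2+\frac{F(\psi)}{r^2},\qquad p:=\psi_t\psi_r,\qquad P:=\frac{r^2(\psi_t^2+\psi_r^2)}2-F(\psi),$$
$$\Pi:=P+\frac M2\psi^2=\frac{r^2(\psi_t^2+\psi_r^2)+\psi^2}2+\frac{|\psi|^q}q .$$
Then $r^2|e|+r^2|p|+|P|\lesssim\Pi$. The conserved energy is $E=\int_0^\infty e\,r\,dr$. Equation (2.1) gives
$$\partial_t(re)=\partial_r(rp), \tag{2.4}$$
$$\partial_t(r^2p)=\partial_rP-r\psi_t^2, \tag{2.5}$$
$$\tfrac12\big(\partial_t^2-\partial_r^2-r^{-1}\partial_r\big)\psi^2=\psi_t^2-\psi_r^2-r^{-2}\big(k^2\psi^2-|\psi|^q\big). \tag{2.6}$$

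By a *solution* of (2.1) in an open subset of $\{r>0\}$ we mean a continuous distributional solution in $H^1_{\rm loc}$. The right side of (2.2) is then continuous. So, locally, $w=A(t-r)+B(t+r)+w_1$ with $A,B\in H^1$ and $w_1\in C^1$. Hence (2.2) may be integrated along almost every null line. By mollification, (2.4) and (2.5) may be integrated over polygons against Lipschitz weights.

For a finite energy solution, $\Pi/r$ is integrable in $r$, locally uniformly in $t$. We can then integrate (2.5) down to $r=0$. For every compactly supported Lipschitz function $\theta(t)\ge0$, this gives
$$\int\theta P(t,\rho)\,dt=\iint_{r<\rho}\big(\theta r\psi_t^2-\theta'r^2p\big)\,dr\,dt\ge-\iint_{r<\rho}|\theta'|\,\Pi\,dr\,dt. \tag{2.7}$$

### 2.2. Estimates in the radial direction

**Lemma 2.1.** *Let $J$ be a compact interval, $r_0>0$, and $\Omega:=\{(t,r):r\ge r_0,\ \operatorname{dist}(t,J)\le r-r_0\}$. Let $\zeta\ge0$ be Lipschitz and equal to $1$ on $J\times\{r_0\}$. Suppose that $\Omega\cap\operatorname{supp}\zeta$ is compact and that $\psi$ is a solution in a neighborhood of it. Then*
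$$\int_J\Pi(t,r_0)\,dt\lesssim\min\Big\{\iint_\Omega\Big(\frac r{r_0}\Big)^M|\nabla\zeta|\,\Pi,\ \iint_\Omega|\nabla\zeta|\,(1+\Pi)\Big\}. \tag{2.8}$$
*The first bound also holds for the linearization of (2.1) at $0$, with $|\psi|^q$ omitted from $\Pi$.*

*Proof.* Suppose that $\partial_rZ-\partial_tX\ge0$ and $|X|\le Z$. Multiply by $\zeta$ and integrate over $\Omega$. The terms on the null sides have a favorable sign, so $\int_JZ(t,r_0)\,dt\lesssim\iint_\Omega|\nabla\zeta|Z$.

By (2.5) and $r|\psi\psi_r|\le\Pi$, this applies to $(Z,X)=(r^M\Pi,r^{M+2}p)$. It also applies to $(Z,X)=(P+C,r^2p)$, where $C$ is so large that $C\ge\max F$ and $P+C\simeq1+\Pi$. ∎

Since $r|\psi\psi_t|\le\Pi$, we also have
$$\sup_{t\in J}\psi(t,r)^2\lesssim\big(|J|^{-1}+r^{-1}\big)\int_J\Pi(t,r)\,dt. \tag{2.9}$$
Take for $\zeta$ a function of $r$ which decreases from $1$ to $0$ on $[R,2R]$. Then (2.8) gives, for $0<r\le R$,
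$$\int_{-2R}^{2R}\Pi(t,r)\,dt\lesssim R\min\big\{(R/r)^MY,\ 1+Y\big\},\qquad Y:=\frac1{R^2}\iint_{\Sigma\cap\{R\le r\le2R\}}\Pi. \tag{2.10}$$

### 2.3. Two consequences of the conservation of energy

In this subsection $\boldsymbol u$ is a finite energy solution on a time interval $I$. A *curve* is the graph $t=\gamma(r)$ of a piecewise affine function $\gamma:[a,b]\to I$ with $a>0$ and $|\gamma'|\le1$. Its flux is
$$\Phi(\gamma):=\int_a^b(e+\gamma'p)\,r\,dr=\int_a^b\Big[\frac12\Big(\frac d{dr}\psi(\gamma(r),r)\Big)^2+\frac{1-\gamma'^2}2\psi_t^2+\frac{F(\psi)}{r^2}\Big]r\,dr .$$
By (2.4), the flux depends only on the endpoints.

**Lemma 2.2.** *There is $\eta_0>0$ with the following property. Suppose that $b\ge2a$, that $|\psi|\le\kappa/2$ on $\gamma$, and that $\Phi(\gamma)\le\eta_0$. Then $\psi^2\lesssim\Phi(\gamma)$ and $|\psi|\le\kappa/4$ on every curve with the same endpoints. On each horizontal piece of such a curve, the square of the local $\mathcal E$ norm is $\lesssim\Phi(\gamma)$.*

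*Proof.* On any curve where $|\psi|\le\kappa/2$, the flux is coercive. There (2.3) gives $\psi^2\lesssim\Phi(\gamma)$, hence $|\psi|\le\kappa/4$ if $\eta_0$ is small. Now argue by continuity along convex combinations of the two curves. ∎

**Lemma 2.3.** *Let $\theta_0\ge0$ be a nonzero smooth function supported in $[1,2]$. Let $\chi_0:[0,\infty)\to[0,1]$ be smooth, compactly supported, and equal to $1$ on $[0,y_0]$, where $y_0>0$. Put $\theta=\theta_0^D$ and $\chi=\chi_0^D$. If $T>0$ and $[T,2T]\subset I$, then*
$$c\int\theta(t/T)\|\boldsymbol u(t)\|^2_{\mathcal E(0,y_0t)}\,dt\le\iint\theta(t/T)\chi(r/t)\,e\,r\,dr\,dt+CT,$$
*where $c,C>0$ do not depend on $T$.*

*Proof.* Fix $b\in(2,q)$. The sum of $be$ and the right side of (2.6) is comparable to $\Pi/r^2$. Multiply this sum by $r\zeta$, where $\zeta:=\theta(t/T)\chi(r/t)$, and integrate by parts. There is no contribution from $r=0$, because $\Pi/r$ is integrable and $\zeta_r=0$ near $r=0$.

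The function $(\partial_t^2-\partial_r^2-r^{-1}\partial_r)\zeta$ is $O(T^{-2}\zeta^{2/q})$. Hence
$$c\iint\zeta\,\Pi\,\frac{dr}r\,dt\le b\iint\zeta e\,r\,dr\,dt+C\iint\zeta^{2/q}\psi^2\Big(\frac rT\Big)^2\frac{dr}r\,dt .$$
By Young's inequality, the last term is at most a small multiple of $\iint\zeta|\psi|^q\,\frac{dr}r\,dt$, plus $CT$. ∎

## 3. A rigidity theorem

We call $\psi\in C^1(\mathbb R\times(0,\infty))$ *non-radiative* if it is bounded on $\Sigma_1$ and, for all $(t,r)$,
$$a_\pm(t,r)=\pm\int_0^\infty(r+s)^{-3/2}g\big(\psi(t\mp s,r+s)\big)\,ds. \tag{3.1}$$
Such a function solves (2.1). Every ray in (3.1) eventually enters $\Sigma_R$, and a ray which starts in $\Sigma_R$ stays there.

**Theorem 3.1** (Rigidity). *There is $\delta=\delta(D)\in(0,1)$ with the following property. Let $\psi$ be non-radiative, with $|\psi|\le\delta$ on $\Sigma_1$. Assume that*
$$\liminf_{\rho\to0}\int\theta(t)P(t,\rho)\,dt\ge0 \tag{3.2}$$
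*for every compactly supported Lipschitz function $\theta\ge0$. Then $\psi=0$, or $\psi=\pm Q(r/\lambda)$ for some $\lambda>0$.*

### 3.1. Linear non-radiative waves

For each integer $0\le j\le k$, let
$$\varphi_j:=\sum_{0\le i\le j/2}c_{j,i}\,t^{j-2i}r^{2i-k},$$
where
$$c_{j,0}=1,\qquad 4i(i-k)c_{j,i}=(j-2i+2)(j-2i+1)c_{j,i-1}.$$
The recursion is solvable because $i\le k/2$. The function $\varphi_j$ solves the linearization of (2.1) at $0$ and is homogeneous of degree $j-k$. Let $\mathcal N$ be the span of the $\varphi_j$.

**Lemma 3.2.** *Let $\psi_n$ be non-radiative and let $\varepsilon_n>0$ tend to $0$. Suppose that $\psi_n\to0$ uniformly on $\Sigma_1$, and that $|\psi_n|\le C_0\varepsilon_nr^{1/4}$ on $\Sigma_1$. Then a subsequence of $\psi_n/\varepsilon_n$ converges in $C^1_{\rm loc}(\mathbb R\times(0,\infty))$ to an element of $\mathcal N$.*

*Proof.* **Step 1.** By (3.1), $\Pi[\psi_n]\lesssim\varepsilon_n^2r^{1/2}$ on $\Sigma_1$. By (2.10) and (2.9), $\psi_n/\varepsilon_n$ is locally bounded in the whole half-plane. By (3.1), so is its gradient.

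We extract a locally uniform limit $\varphi$. Dominated convergence in (3.1) shows that the convergence holds in $C^1_{\rm loc}$. The limit satisfies $|\varphi|\le C_0r^{1/4}$ on $\Sigma_1$. It also satisfies the linear version of (3.1), in which $g(\varphi)$ is replaced by $(\frac14-k^2)\varphi$.

**Step 2.** Let $v\in C^1$ satisfy the linear version of (3.1), with $|v|\le Ar^{-b}$ on $\Sigma_1$ for some $b>-\frac12$. Then
$$|a_\pm[v]|\le\frac{k^2-\frac14}{b+\frac12}\,A\,r^{-b-1/2}\quad\text{on }\Sigma_1 .$$
In particular $|v_t|\lesssim Ar^{-b-1}$ there. We can differentiate (3.1) in $t$, and also along the rays. So $v_t$ is $C^1$ and satisfies the same identity.

If $b>k$, we integrate $\partial_r(r^{1/2}v)$ from $r=\infty$ and find
$$|v|\le\frac{k^2-\frac14}{b^2-\frac14}\,Ar^{-b}\quad\text{on }\Sigma_1 .$$
Taking the best constant $A$, we conclude that $v=0$ on $\Sigma_1$.

It follows that $|\partial_t^j\varphi|\lesssim_jr^{1/4-j}$ on $\Sigma_1$ for all $j$. Since $2k$ is an integer, $\partial_t^j\varphi=0$ there for $j>k$. So on $\Sigma_1$, $\varphi$ is a polynomial in $t$ of some degree $j\le k$.

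Its leading coefficient solves the stationary linear equation and is $O(r^{1/4})$, so it equals $cr^{-k}$. The function $\varphi-c\varphi_j$ has lower degree and obeys the same bounds on its time derivatives. By induction, $\varphi$ agrees on $\Sigma_1$ with an element of $\mathcal N$. By the linear case of (2.10), they agree everywhere. ∎

### 3.2. The flux through a timelike line

Let $\psi$ be non-radiative, with $|\psi|\le\delta\le1$ on $\Sigma_1$. For $r\ge1$ set
$$h(r):=\max_{|t|\le4r}|\psi(t,r)|,\qquad \varepsilon(r)^2:=\int_r^\infty\Big(\frac rs\Big)^{1/2}h(s)^2\,\frac{ds}s .$$
Then $\varepsilon\le\sqrt2\,\delta$, and
$$r(\varepsilon^2)'=\tfrac12\varepsilon^2-h^2,\qquad \varepsilon(r)\le(r/R)^{1/4}\varepsilon(R)\quad\text{for }r\ge R\ge1. \tag{3.3}$$

By (3.1) and the Cauchy–Schwarz inequality, $|a_\pm|\lesssim r^{-1/2}\varepsilon(r)$ on $\Sigma_1$. Comparing $w(t,r)$ with its average over the radii in $[r,2r]$, we obtain
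$$h(r)\lesssim\varepsilon(r),\qquad \Pi(t,r)\lesssim\varepsilon(r)^2\quad\text{on }\Sigma_1. \tag{3.4}$$

The following quantity will appear as a boundary term:
$$\mathfrak f:=\frac{r^2}{\sqrt3}(2\psi_t+\psi_r)(\psi_t+2\psi_r)-r^2(e+2p).$$

**Lemma 3.3.** *There are $c_1>0$, $L\ge2$ and $\delta\in(0,1)$ such that, for $\psi$ as above,*
$$\mathfrak f(t,LR)\le-c_1h(LR)^2+\frac{c_1}4\varepsilon(R)^2\qquad\text{if }R\ge1,\ |t-2LR|\le R. \tag{3.5}$$
*Moreover, if $T\ge8$, $|t_0|\le1$ and $r_1\ge LT$, then*
$$\int_{(T+t_0)/2}^{r_1}\mathfrak f(2r-T,r)\frac{dr}r\le C\varepsilon(T/4)^2+c_1\varepsilon(r_1)^2-\frac{c_1}4\int_{LT}^{r_1}\varepsilon^2\,\frac{dr}r. \tag{3.6}$$

*Proof.* **Step 1** (The linear case). Let $\mathfrak f_0$ be the quadratic part of $\mathfrak f$. Suppose first that $k$ is an integer, and write $\varphi_k=\Theta(z)$ with $z=t/r$. Then
$$(1-z^2)\Theta''-z\Theta'+k^2\Theta=0.$$
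Hence $\frac12(1-z^2)\Theta'^2+\frac12k^2\Theta^2$ is a constant $c_2$. Evaluating at $z=0$ shows that $c_2>0$.

On the line $t=2r$ we have $2\partial_t\varphi_k+\partial_r\varphi_k=0$. On that line, the quadratic part of $r^2(e+2p)$ is the constant just computed. Thus $\mathfrak f_0[\varphi_k](2r,r)=-c_2$.

By (3.3) and (3.4), there is $C_0=C_0(D)$ such that $h(r)\le C_0(r/R)^{1/4}\varepsilon(R)$ for $r\ge R$. Let $\varphi\in\mathcal N$ satisfy $|\varphi|\le C_0r^{1/4}$ on $\Sigma_1$. Since $\mathcal N$ has finite dimension, the coefficients of $\varphi$ are bounded.

Let $\alpha$ be the coefficient of $\varphi_k$, with $\alpha=0$ if $k$ is not an integer. All the other modes have degree at most $-\frac12$. So, for $|t-2L|\le1$,
$$\mathfrak f_0[\varphi](t,L)\le-c_2\alpha^2+CL^{-1/2},\qquad h[\varphi](L)^2\le C\alpha^2+CL^{-1}.$$
We choose first $c_1$ small and then $L$ large, so that
$$\mathfrak f_0[\varphi](t,L)+c_1h[\varphi](L)^2\le c_1/8. \tag{3.7}$$

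**Step 2.** Suppose that (3.5) fails for $\psi_n$, $R_n$, $t_n$, with $\delta_n\to0$. By (3.4), $\varepsilon_n:=\varepsilon[\psi_n](R_n)$ is positive. Apply Lemma 3.2 to $\psi_n(R_n\,\cdot,R_n\,\cdot)$. We obtain $\varphi$ as in Step 1 for which the left side of (3.7) is at least $c_1/4$, for some $t$ with $|t-2L|\le1$. This is a contradiction.

**Step 3.** By (3.3) and (3.4), the part $r\le LT$ of the integral in (3.6) is $O(\varepsilon(T/4)^2)$. On the remaining part, (3.5) applies with $R=r/L\ge T$ and gives the upper bound
$$-c_1\int_{LT}^{r_1}h^2\,\frac{dr}r+\frac{c_1}4\int_T^{r_1}\varepsilon^2\,\frac{dr}r .$$
By (3.3),
$$\int_{LT}^{r_1}h^2\,\frac{dr}r\ge\frac12\int_{LT}^{r_1}\varepsilon^2\,\frac{dr}r-\varepsilon(r_1)^2,\qquad\int_T^{LT}\varepsilon^2\,\frac{dr}r\lesssim\varepsilon(T/4)^2 .$$
This proves (3.6). ∎

### 3.3. Proof of Theorem 3.1

Let $\delta$ be given by Lemma 3.3. By (2.10) and (3.4), for $R\ge1$ and $0<r\le R$ we have
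$$\int_{-2R}^{2R}\Pi(t,r)\,dt\lesssim R\min\big\{1,(R/r)^M\varepsilon(R)^2\big\}. \tag{3.8}$$

**Step 1** (A monotonicity formula). Fix $T\ge8$. Put $\bar t:=t+T$ and $\tau:=(\bar t^2-r^2)^{1/2}$. For $r\le\bar t/2$ define
$$J^0:=\frac{r^2p}\tau+\Big(\frac{\bar t}\tau-1\Big)re,\qquad J^1:=\frac P\tau+\Big(\frac{\bar t}\tau-1\Big)rp .$$
From (2.4), (2.5) and $P+r^2e=r^2(\psi_t^2+\psi_r^2)$ we get
$$\partial_tJ^0-\partial_rJ^1=-\frac{r(\bar t\psi_t+r\psi_r)^2}{\tau^3}. \tag{3.9}$$
On the line $r=\bar t/2$, one checks that $(J^1+\frac12J^0)\,dt=\mathfrak f\,dr/r$. Set
$$\mathcal J(t):=\int_0^{\bar t/2}J^0\,dr,\qquad \mathcal B(t):=\int_0^{\bar t/2}\frac{r(\bar t\psi_t+r\psi_r)^2}{\tau^3}\,dr .$$

Let $\sigma\in(0,1]$ and $S\ge2LT$. Let $\theta$ be the average of the functions $\mathbf 1_{[t_0,t_1]}$ over $t_0\in[-\sigma,\sigma]$ and $t_1\in[S,2S]$. It is Lipschitz and equals $1$ on $[\sigma,S]$.

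Multiply (3.9) by $\theta(t)$ and integrate over $\rho<r<\bar t/2$. At $r=\rho$ we have $J^1=P/\bar t+O(\rho\Pi)$. So (3.2) and (3.8) give $\liminf_{\rho\to0}\int\theta J^1(t,\rho)\,dt\ge0$. Therefore
$$\int_\sigma^S\mathcal B\,dt\le\frac1{2\sigma}\int_{-\sigma}^\sigma\mathcal J\,dt-\frac1S\int_S^{2S}\mathcal J\,dt+\int\theta(2r-T)\,\mathfrak f(2r-T,r)\,\frac{dr}r .$$

Since $|J^0|\lesssim\Pi/\bar t$, the second term on the right is controlled by (3.8) with $R=2S$. The third is an average of the integrals in (3.6), with $r_1\in[S/2,3S/2]$. We obtain
$$\begin{aligned}\int_\sigma^S\mathcal B\,dt+\frac{c_1}4\int_{LT}^{S/2}\varepsilon^2\,\frac{dr}r\le{}&\frac1{2\sigma}\int_{-\sigma}^\sigma\mathcal J\,dt+C\varepsilon(T/4)^2\\&+C\varepsilon(S/2)^2+C\int_0^1\min\{1,y^{-M}\varepsilon(2S)^2\}\,dy .\end{aligned}$$

The right side is bounded as $S\to\infty$, so $\int_1^\infty\varepsilon^2\,dr/r<\infty$. By (3.3) and (3.4), $\varepsilon(r)\to0$ and $h(r)\to0$ as $r\to\infty$. Hence the last two terms vanish in the limit, and
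$$\int_\sigma^\infty\mathcal B\,dt\le\frac1{2\sigma}\int_{-\sigma}^\sigma\mathcal J\,dt+C\varepsilon(T/4)^2. \tag{3.10}$$

**Step 2** (Both time directions). The hypotheses are invariant under time reversal. So (3.10) holds for both functions $\psi^\pm(t,r):=\psi(\pm t,r)$. Set
$$A(T):=1+\int_1^T\varepsilon(r)^2\,r\,dr .$$
For $|t|\le1$ and $r\le\bar t/2$,
$$J^0=\frac{r^2p}T+O\Big(\frac{(1+r)\Pi}{T^2}\Big).$$
When $r\ge T/4$, the first term can be included in the error.

Time reversal changes the sign of $p$. Thus the leading terms cancel when we add (3.10) for $\psi^+$ and for $\psi^-$. By (3.4) and (3.8), the errors add up to at most $C_\sigma T^{-2}A(T)$. By (3.3), also $\varepsilon(T/4)^2\lesssim T^{-2}A(T)$. Since $\tau\le2T$ for $t\le T$, we arrive at
$$\sum_\pm\int_\sigma^T\!\!\int_0^{T/2}\Big(\Big(1+\frac tT\Big)\psi^\pm_t+\frac rT\psi^\pm_r\Big)^2r\,dr\,dt\le C_\sigma\frac{A(T)}T. \tag{3.11}$$

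**Step 3** (Fast decay). Suppose that $r^{3/4}h(r)$ is bounded. Then $A(T)=O(T^{1/2})$. Letting $T\to\infty$ in (3.11), we find $\psi_t=0$ for $|t|>\sigma$. As $\sigma$ is arbitrary, $\psi$ is stationary.

By (2.5), $P$ is then constant, and by (3.4) it tends to $0$ as $r\to\infty$. So $r^2\psi_r^2=2F(\psi)$, which gives the conclusion.

**Step 4** (Slow decay is impossible). Suppose that $r^{3/4}h(r)$ is unbounded. The function $h$ is continuous and tends to $0$. So we can choose $T_n\ge1$ which maximizes $h(r)\min\{1,(r/n)^{3/4}\}$. With $h_n:=h(T_n)$, we have
$$h(r)\le h_n\max\{1,(T_n/r)^{3/4}\}\quad\text{for }r\ge1,\qquad T_n^{3/4}h_n\ge\max_{1\le r\le n}r^{3/4}h(r)\to\infty .$$
Hence $T_n\to\infty$, $h_n\to0$, and $A(T_n)\lesssim1+h_n^2T_n^2\lesssim h_n^2T_n^2$.

By Lemma 3.2, a subsequence of $h_n^{-1}\psi(T_n\,\cdot,T_n\,\cdot)$ converges in $C^1_{\rm loc}$ to some $\varphi\in\mathcal N$. This limit is nonzero, since $\max_{|t|\le4}|\varphi(t,1)|=1$. Rescaling (3.11) with $\sigma=1$ and using Fatou's lemma, we get
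$$\sum_\pm\int_0^1\!\!\int_0^{1/2}\big((1+t)\varphi_t^\pm+r\varphi_r^\pm\big)^2\,r\,dr\,dt<\infty. \tag{3.12}$$

By the definition of $\mathcal N$, the function $\varphi$ equals $c(t)r^{-k}$ plus terms with higher powers of $r$, where $c$ is a nonzero polynomial. Because $k\ge1$, the function $r^{1-2k}$ is not integrable at $0$. So (3.12) forces the two polynomial identities
$$(t+1)c'=kc,\qquad(t-1)c'=kc .$$
They imply $c=0$, a contradiction. ∎

## 4. The self-similar region

We treat the two cases together, as in [12].

- In the *global case*, the solution is defined on $I_*=[T_0,\infty)$, and $T_*:=\infty$. We are free to translate time.
- In the *blow-up case*, we reverse and translate time so that $I_*=(0,T_0]$ and the blow-up occurs at $T_*:=0$. We are free to decrease $T_0$.

In the blow-up case, $\mathfrak m(u)=\limsup_{t\to0}\sup_{r\ge t}t^k|u(t,r)|$.

### 4.1. Blow-up with a bounded sequence of times

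**Lemma 4.1.** *In the blow-up case, suppose that $\psi$ is bounded on $I_*\times[\rho,\infty)$ for every $\rho>0$. Then $\boldsymbol u(t)$ converges in $\mathcal E(\rho,\infty)$ as $t\to0$, for every $\rho>0$.*

*Proof.* The right side of (2.2) is bounded in $L^2(\rho/2,\infty)$, uniformly in $t$. Integrate (2.2) along null lines, starting from a fixed time $t_1<\rho/2$. This shows that $a_\pm(t)$ converge in $L^2(\rho,\infty)$. Integrating $w_t$ in time, we see that $w(t)/r$ converges as well. ∎

**Lemma 4.2.** *In the blow-up case, if $\liminf_{t\to0}\|\boldsymbol u(t)\|_{\mathcal E}<\infty$, then $\mathfrak m(u)=0$.*

*Proof.* Let $t_n\to0$ with $\|\boldsymbol u(t_n)\|_{\mathcal E(0,\infty)}\le A$. Fix $\rho>0$ and put $y(t):=\sup_{r\ge\rho-t}|\psi(t,r)|$. For $n$ large and $t\le t_n$, d'Alembert's formula for (2.2) gives
$$y(t)\le CA+C\frac{t_n^2}{\rho^2}\sup_{t\le s\le t_n}\big(y(s)+y(s)^{q-1}\big).$$
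By continuity, $y\le CA+1$ on $(0,t_n]$ if $n$ is large. So Lemma 4.1 applies. The limit $\boldsymbol u_0^*$ has norm at most $A$ on every interval $(\rho,\infty)$, and hence belongs to $\mathcal E$.

Given a small $\eta>0$, choose $\rho<T_0$ with $\|\boldsymbol u_0^*\|_{\mathcal E(0,\rho)}\le\eta$. Let $t<r\le\rho/4$. For small $t'>0$ we have $\|\boldsymbol u(t')\|_{\mathcal E(r-t,\rho)}\le2\eta$, and there is a curve from $(t',r-t)$ to $(t',\rho)$ through $(t,r)$. By (2.3) and Lemma 2.2, $|\psi(t,r)|\lesssim\eta$. By continuity this holds for $r=t$ too.

Since $t^k|u|=(t/r)^k|\psi|$ and $\psi$ is bounded for $r\ge\rho/4$, we get $\mathfrak m(u)\lesssim\eta$. ∎

### 4.2. Extraction of the radiation

For the rest of this section and in Section 5, we make the following assumption:
$$\text{either }T_*=\infty,\qquad\text{or }\ T_*=0\ \text{ and }\ \mathfrak m(u)<\kappa. \tag{4.1}$$
Let $E_c(t):=\int_0^te\,r\,dr$ be the energy inside the cone.

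**Proposition 4.3.** *After translating time or decreasing $T_0$, the following statements hold.*

*(a) $\|\boldsymbol u(t)\|_{\mathcal E(t,\infty)}$ is bounded on $I_*$.*

*(b) $E_c$ is bounded above, and $\|\boldsymbol u(t_n)\|_{\mathcal E(0,t_n/2)}$ is bounded for some sequence $t_n\to T_*$.*

*(c) For every $y\in(0,1)$, $\sup_{yt\le r\le t}|\psi(t,r)|\to0$ as $t\to T_*$.*

*(d) There are $G,H\in L^2(0,\infty)$ such that, for $r<t$ and $t$ near $T_*$, along almost every null line,*
$$\begin{aligned}a_-(t,r)&=G(t-r)-\int_0^{s_*}(r+s)^{-3/2}g\big(\psi(t+s,r+s)\big)\,ds,\\ a_+(t,r)&=H(t+r)+\int_0^{(t-r)/2}(r+s)^{-3/2}g\big(\psi(t-s,r+s)\big)\,ds .\end{aligned} \tag{4.2}$$
*Here $s_*=\infty$ in the global case and $s_*=T_0-t$ in the blow-up case.*

*Proof.* We will show along the way that
$$\int_{I_*}\Big[\Big(\frac d{dr}\psi(r,r)\Big)^2+\frac{\psi(r,r)^2}{r^2}\Big]r\,dr<\infty. \tag{4.3}$$

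**Step 1** (The exterior of the cone in the global case). Choose $R$ so large that the initial data are small in $\mathcal E(R,\infty)$. Translate time so that the initial time is $T_0=R$.

We apply Lemma 2.2 to the segment $\{T_0\}\times[T_0,b]$. We compare it with the curve that follows the cone up to $(t,t)$, continues horizontally, and descends along a null line to $(T_0,b)$. Letting $b\to\infty$, we obtain (a), (4.3), and $|\psi|\le\kappa/4$ for $r\ge t$.

In particular $e\ge0$ for $r\ge t$, so $E_c\le E$. For the same reason, $\int\chi(r/t)e\,r\,dr\le E$ when $y_0=1$ in Lemma 2.3. That lemma yields $t_n\to\infty$ with $\|\boldsymbol u(t_n)\|_{\mathcal E(0,t_n)}\le A$. This proves (b) in the global case.

**Step 2** (A bound near the cone). In the blow-up case, decrease $T_0$ so that $|\psi(t,t)|\le\kappa'<\kappa$ on $I_*$. Then put $t^*:=T_0$ and $A:=\|\boldsymbol u(T_0)\|_{\mathcal E(0,T_0)}$. In the global case, let $t^*$ be any of the times $t_n$. We claim that, for $\omega=\omega(A)\in(0,1)$ small,
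$$|\psi|\le2\kappa\quad\text{on}\quad\Gamma:=\{(t,r):\ 0\le t-r\le\omega r,\ \ t\in I_*,\ \ \tfrac{t+r}2\in I_*\}.$$

If not, choose a point $(t,r)\in\Gamma$ with $t\le t^*$ and $|\psi(t,r)|\ge2\kappa$, with $r$ as large as possible. Consider the null segment joining it to $(\frac{t+r}2,\frac{t+r}2)$. Consider also the outgoing rays from this segment, up to time $t^*$. They lie in $\Gamma$, at larger radii, so $|\psi|\le2\kappa$ on them.

By (2.2), at the point $(t',r')$ of the segment with $t'-r'=\xi$,
$$|a_-(t',r')|\le|a_-(t^*,t^*-\xi)|+Cr^{-1/2}.$$
The derivative of $w$ along the segment with respect to $\xi$ is $\frac12a_-$, and $\|a_-(t^*)\|_{L^2(0,t^*)}\lesssim A$. Integrating over $0\le\xi\le t-r$, we get
$$|\psi(t,r)|\le(1+\omega)^{1/2}\kappa+CA\omega^{1/2}+C\omega<2\kappa .$$
This contradiction proves the claim.

In the blow-up case, set $G(\xi):=a_-(T_0,T_0-\xi)$ for $\xi<T_0$, and $G:=0$ elsewhere. In the global case, set $G(\xi):=\lim_{t\to\infty}a_-(t,t-\xi)$. This limit exists for almost every $\xi$ by (2.2), since each outgoing ray ends in $\Gamma$. Fatou's lemma along $t_n$ shows that $G\in L^2$. The first formula in (4.2) follows.

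**Step 3** (The flux in the blow-up case). By the conservation of $E$ and (2.4) in the region $r>t$, the difference $E_c(t_2)-E_c(t_1)$ is the flux through the cone between $t_1$ and $t_2$. Since $|\psi|\le\kappa'$ there, this flux dominates the corresponding part of the integral (4.3). In particular $E_c$ is nondecreasing, so $E_c\le E_c(T_0)$.

Apply Lemma 2.3 with $y_0=(1+\omega)^{-1}$ and $\chi_0$ supported in $[0,1]$. By Step 2, $F(\psi)\ge-C$ on $\Gamma$, and so $\int\chi(r/t)e\,r\,dr\le E_c(t)+C$. Thus
$$c\int\theta(t/T)\|\boldsymbol u(t)\|^2_{\mathcal E(0,t/2)}\,dt\le\int\theta(t/T)E_c(t)\,dt+CT .$$
This gives (b). It also shows that the monotone function $E_c$ is bounded below, which gives (4.3).

In both cases, (4.3) and (2.3) imply that $\psi(t,t)\to0$ as $t\to T_*$. By (4.3), the function $H(\eta):=a_+(\eta/2,\eta/2)$, extended by zero, is in $L^2$. This completes the proof of (d).

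**Step 4** (Proof of (c)). Let $\beta$ be the upper limit of $|\psi(t,r)|$ as $t\to T_*$ within $\Gamma$. On $\Gamma$, both integrals in (4.2) are bounded by $(C\beta+o(1))r^{-1/2}$, where $C$ depends only on $D$. In the blow-up case, note that the part of a ray after any fixed positive time contributes $O(1)=o(r^{-1/2})$.

Since $G\in L^2$, we have $\int_0^t|G|=o(t^{1/2})$ as $t\to T_*$. Repeating the integration of Step 2, we get $\beta\le C\omega\beta$. So $\beta=0$, if $\omega$ was chosen small enough.

On $\Gamma':=\Gamma\cap\{t-r\ge\omega r/2\}$, both $t-r$ and $t+r$ are comparable to $t$. Hence (4.2) gives
$$\int_{\{r:(t,r)\in\Gamma'\}}\Pi(t,r)\,dr=o(t)\quad\text{as }t\to T_* .$$

Now let $yt\le r_0\le t/(1+\omega)$. Apply the first bound in (2.8) with $J=[t,2t]$. Take for $\zeta$ a function of the ratio of time to radius, equal to $1$ when this ratio is at least $1+\omega$, and to $0$ when it is at most $1+\omega/2$.

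On $\Omega\cap\operatorname{supp}\zeta$, all times and radii are comparable to $t$. There, $\nabla\zeta$ is $O(1/t)$ and is supported in $\Gamma'$. So $\int_J\Pi(s,r_0)\,ds=o(t)$, uniformly in $r_0$. Together with (2.9) and $\beta=0$, this proves (c).

**Step 5** (Proof of (a) in the blow-up case). By (4.3), we can choose $t_1$ so that $|\psi|\le\kappa/4$ on the cone for $t\le t_1$, and the flux through this part of the cone is at most $\eta_0/2$. Next choose $\rho>0$ so that $|\psi|\le\kappa/2$ on $\{t_1\}\times[t_1,t_1+\rho]$, and the flux through this segment is at most $\eta_0/2$.

For $t\le t_1/2$ we apply Lemma 2.2 to two curves from $(t,t)$ to $(t_1,t_1+\rho)$. The first passes through $(t_1,t_1)$ and the second through $(t,t+\rho)$. We conclude that $\|\boldsymbol u(t)\|_{\mathcal E(t,t+\rho)}$ is bounded.

By Lemma 4.1, it remains to show that $\psi$ is bounded on $I_*\times[\rho,\infty)$ for each $\rho>0$. Lemma 2.2, applied backwards from time $T_0$ as in Step 1, gives this for $r\ge R_0$ with $R_0$ large. For small $t$, put
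$$y(t):=\max\{|w(t,r)|:\rho-t\le r\le R_0+t\}.$$
We have $w_{tt}-w_{rr}=Vw$ with $V=|u|^{2/k}-(k^2-\frac14)r^{-2}$. Let $v(t)$ be the maximum of $|V|$ over the same range of $r$. For any fixed small $t_2$, d'Alembert's formula gives
$$y(t)\le C(t_2)+\int_t^{t_2}(s-t)v(s)y(s)\,ds\qquad\text{for }t\le t_2. \tag{4.4}$$

For $j>0$ we have $\int_t^\infty(s-t)s^{-j-2}\,ds=t^{-j}/(j(j+1))$. So (4.4) implies
$$\limsup_{t\to0}t^2v(t)<j(j+1)\quad\Longrightarrow\quad y(t)\lesssim t^{-j}.$$
Since $\mathfrak m(u)<\kappa$, this applies with some $j<k$. Then $v(t)\lesssim t^{-2j/k}=o(t^{-2})$, so it applies with every $j>0$. Taking $j$ small, we find that $sv(s)y(s)$ is integrable at $0$. By (4.4), $y$ is bounded. ∎

## 5. Decomposition of the solution

We keep the assumption (4.1). In this section the scales are numbered from the largest to the smallest.

**Proposition 5.1.** *There are an integer $N\ge0$, signs $\iota_j(t)$, and positive functions $\mu_1(t),\dots,\mu_N(t)$ such that, with $\mu_0(t):=t$,*
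$$\sup_{0<r\le t}\Big|\psi(t,r)-\sum_{j=1}^N\iota_j(t)Q\big(r/\mu_j(t)\big)\Big|+\sum_{j=1}^N\frac{\mu_j(t)}{\mu_{j-1}(t)}\to0\quad\text{as }t\to T_* .$$

### 5.1. The next scale

We say that $(\mathrm B_N)$ holds if there are signs and scales, defined for all $t$ near $T_*$, with the following properties.

1. $\mu_j/\mu_{j-1}\to0$ for $1\le j\le N$.
2. For every $c>0$, $\ \sup_{c\mu_N(t)\le r\le t}\big|\psi(t,r)-\sum_{j=1}^N\iota_j(t)Q(r/\mu_j(t))\big|\to0$.
3. For $t$ near $T_*$ and $|s-t|\le\mu_N(t)/2$, we have $\frac12\le\mu_N(s)/\mu_N(t)\le2$.

By Proposition 4.3(c), $(\mathrm B_0)$ holds. Assume $(\mathrm B_N)$, and write $\mu:=\mu_N$. Property 3, applied at time $s$, shows that for $s,t$ near $T_*$,
$$\mu(s)\le2\mu(t)+2|s-t|. \tag{5.1}$$

Let $\delta$ be given by Theorem 3.1, and note that $\delta<\kappa=\max Q$. Let $r_\delta$ be the larger of the two solutions of $Q(r)=\delta$. Fix $c_0\in(0,1)$ such that $Q\le\delta/2$ on $(0,c_0]$. Define
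$$\nu(t):=\sup\{r\in(0,c_0\mu(t)]:|\psi(t,r)|\ge\delta\},$$
with $\nu(t):=0$ if this set is empty.

By properties 1 and 2, $\nu/\mu\to0$. Let $t$ be near $T_*$. By property 3, for $s$ close to $t$ we may replace the upper limit $c_0\mu(s)$ in the definition of $\nu(s)$ by the constant $c_0\mu(t)/2$. Hence, near $T_*$:

- $\nu$ is upper semicontinuous;
- $|\psi(t,\nu(t))|=\delta$ whenever $\nu(t)>0$;
- the set $\{\nu>0\}$ is closed, because $\psi\to0$ as $r\to0$ locally uniformly in time.

**Lemma 5.2** (Compactness). *Let $t_n\to T_*$ and $r_n>0$, with $\nu(t_n)\le r_n\ll\mu(t_n)$. Then a subsequence of $\psi(t_n+r_nt,r_nr)$ converges locally uniformly on $\mathbb R\times(0,\infty)$. The limit is $0$ or $\pm Q(r/\lambda)$ for some $\lambda>0$.*

*Proof.* **Step 1** (Choice of a base point). Write $m_n:=\mu(t_n)$. Let $\tilde\nu(s):=\nu(s)$ for $s\ne t_n$, and $\tilde\nu(t_n):=r_n$. This function is upper semicontinuous. Choose $s_n$ which maximizes $\tilde\nu(s)-|s-t_n|/8$ over $|s-t_n|\le m_n/2$, and put $\ell_n:=\tilde\nu(s_n)$. Then
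$$r_n+\tfrac18|s_n-t_n|\le\ell_n\ll m_n,\qquad \nu(s)\le\ell_n+\tfrac18|s-s_n|\quad\text{for }|s-t_n|\le m_n/2 .$$
Set $\psi_n(t,r):=\psi(s_n+\ell_nt,\ell_nr)$ and $L_n:=c_0m_n/(32\ell_n)$, so that $L_n\to\infty$. For $n$ large,
$$|\psi_n(t,r)|\le\delta\qquad\text{if }1+\tfrac18|t|\le r\le L_n. \tag{5.2}$$
This region contains $\Sigma_2\cap\{r\le L_n\}$.

We claim that $\psi_n$ is bounded, uniformly in $n$, on the part of $\Sigma_2$ that corresponds to $\{(t',r'):t'\in I_*,\ r'\le t'\}$ in the original variables. For $r\le L_n$ this is (5.2). For $r>L_n$ we have $r'\gtrsim m_n$ and $|t'-t_n|\le5r'$. If $t'$ is near $T_*$, then (5.1) gives $\mu(t')\lesssim r'$, and property 2 provides the bound. The remaining times form a compact subset of $I_*$, on which $\psi$ is bounded.

**Step 2** (Passage to the limit). The formulas (4.2) hold for $\psi_n$, with $G$ and $H$ replaced by
$$G_n(\xi):=\ell_n^{1/2}G(s_n+\ell_n\xi),\qquad H_n(\eta):=\ell_n^{1/2}H(s_n+\ell_n\eta).$$
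We have $\ell_n\ll s_n$ and $s_n\to T_*$. So $G_n,H_n\to0$ in $L^2_{\rm loc}(\mathbb R)$, and the upper limits of integration tend to infinity, locally uniformly in $(t,r)$.

By Step 1, $\Pi[\psi_n]$ is bounded in $L^1$ on $\Sigma\cap\{R\le r\le2R\}$ for each $R\ge2$. By (2.10), for $n$ large,
$$\sup_{0<r\le R}\int_{-2R}^{2R}\Pi[\psi_n](t,r)\,dt\le C_R. \tag{5.3}$$
By (2.9), $\psi_n$ is locally bounded in the whole half-plane. Hence the integrals in (4.2) are locally bounded too. The functions $r^{1/2}\psi_n$ are then locally uniformly $\frac12$-Hölder along both families of null lines. So a subsequence of $\psi_n$ converges locally uniformly to some $\psi_\infty$.

By dominated convergence, $a_\pm[\psi_n]$ converge to the right sides of (3.1) for $\psi_\infty$, which are continuous functions. The convergence holds in $L^2_{\rm loc}$, and in $L^2$ on compact segments where $r$ is constant. Therefore $\psi_\infty$ is $C^1$ and non-radiative, and $|\psi_\infty|\le\delta$ on $\Sigma_2$.

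By (2.7) and (5.3), $\int\theta P[\psi_n](t,\rho)\,dt\ge-C_\theta\rho$ for $\rho\le1$. This inequality passes to the limit and gives (3.2). After a rescaling by $2$, Theorem 3.1 shows that $\psi_\infty$ is $0$ or $\pm Q(r/\lambda)$.

**Step 3** (Return to the original point). If $s_n=t_n$ along a subsequence, then $\ell_n=r_n$ and the proof is finished.

Otherwise $\ell_n=\nu(s_n)$, so $|\psi_\infty|=\delta$ at $r=1$. By (5.2), $|\psi_\infty|\le\delta$ for $r\ge1$. This forces $\psi_\infty=\pm Q(r_\delta r)$, whose modulus exceeds $\delta$ immediately to the left of $r=1$. Since $|t_n-s_n|\le8\ell_n$, it follows that
$$\ell_n\ge r_n\ge\nu(t_n)\ge(1-o(1))\ell_n .$$
So $r_n/\ell_n\to1$. As $\psi_\infty$ does not depend on time, the lemma follows. ∎

### 5.2. Proof of Proposition 5.1

Assume $(\mathrm B_N)$. We draw two consequences from Lemma 5.2.

First, suppose that $t_n\to T_*$ and $\nu(t_n)>0$, and take $r_n=\nu(t_n)$. As in Step 3 above, every limit is $\pm Q(r_\delta r)$. Thus
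$$\psi\big(t_n+\nu(t_n)t,\ \nu(t_n)r\big)-\operatorname{sgn}\psi\big(t_n,\nu(t_n)\big)\,Q(r_\delta r)\to0\quad\text{locally uniformly}. \tag{5.4}$$
For each $C>0$, this gives $\nu(s)\ge(1-o(1))\nu(t_n)$ when $|s-t_n|\le C\nu(t_n)$. If $\nu(s)\ge\nu(t_n)$, we can exchange the roles of $s$ and $t_n$. Therefore
$$\sup_{|s-t_n|\le C\nu(t_n)}\Big|\frac{\nu(s)}{\nu(t_n)}-1\Big|\to0. \tag{5.5}$$

Second, suppose that $r_n>0$ and $\nu(t_n)\ll r_n\ll\mu(t_n)$. Then every limit in Lemma 5.2 has modulus at most $\delta<\max Q$ for all $r>0$, so it is zero. Hence
$$\psi(t_n,r_n)\to0. \tag{5.6}$$

By (5.5), the set $\{\nu>0\}$ is open near $T_*$. It is also closed there. So either $\nu>0$ for all $t$ near $T_*$, or $\nu=0$ for all $t$ near $T_*$.

In the first case, set
$$\mu_{N+1}:=\nu/r_\delta,\qquad \iota_{N+1}(t):=\operatorname{sgn}\psi(t,\nu(t)).$$
Property 1 of $(\mathrm B_{N+1})$ holds since $\nu/\mu\to0$, and property 3 follows from (5.5). It suffices to check property 2 along sequences $(t_n,r_n)$. After extracting a subsequence, one of three situations occurs:

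- If $r_n\simeq\nu(t_n)$, we use (5.4).
- If $\nu(t_n)\ll r_n\ll\mu_N(t_n)$, we use (5.6).
- If $r_n\gtrsim\mu_N(t_n)$, we use $(\mathrm B_N)$.

So $(\mathrm B_{N+1})$ holds.

In the second case, (5.6) applies whenever $0<r_n\ll\mu_N(t_n)$. Together with $(\mathrm B_N)$, this is the conclusion of the proposition.

Finally, $(\mathrm B_N)$ implies
$$\liminf_{t\to T_*}\int_0^{t/2}\psi(t,r)^2\,\frac{dr}r\ge N\int_0^\infty Q^2\,\frac{dr}r .$$
By Proposition 4.3(b), this is impossible for large $N$. So the second case occurs after finitely many steps. ∎

## 6. Conclusion of the proof

### 6.1. Boundedness

**Proposition 6.1.** *Under (4.1), $\sup_{t\in I_*}\|\boldsymbol u(t)\|_{\mathcal E}<\infty$.*

*Proof.* Let $t$ be near $T_*$. By Proposition 5.1, $\psi(t,\cdot)$ is bounded on $(0,t]$. By the same proposition, the set $\{r\le t:|\psi(t,r)|>\kappa/2\}$ has bounded measure for $dr/r$. Both bounds are uniform in $t$. Outside this set, $F(\psi)\gtrsim\psi^2$. Hence
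$$c\,\|\boldsymbol u(t)\|^2_{\mathcal E(0,t)}\le E_c(t)+C .$$
We conclude by parts (a) and (b) of Proposition 4.3. ∎

*Proof of Theorem 1.* If $T_+=\infty$, then (4.1) holds. If $T_+<\infty$ and the norm does not tend to infinity, then (4.1) holds by Lemma 4.2. In both cases the solution is bounded by Proposition 6.1, and it resolves by Theorem A. ∎

### 6.2. The threshold

*Proof of Theorem 2.* For a type II solution, $\mathfrak m(u)=0$ by Lemma 4.2. If $\mathfrak m(u)<\kappa$, the solution is bounded by Proposition 6.1. So $\mathfrak m(u)\ge\kappa$ for every type I solution. It remains to construct a solution with $\mathfrak m(u)=\kappa$.

Let $\chi$ be a smooth, compactly supported radial function with $0\le\chi\le1$ and $\chi=1$ for $r\le1$. Let $u$ have initial data $(0,A\chi)$, with $A>0$. Let $U$ solve
$$U''=U^{q-1},\qquad U(0)=0,\qquad U'(0)=A,$$
and let $T_A$ be its blow-up time. Since $U'^2=A^2+\frac2qU^q$, we have $(T_A-t)^kU(t)\to\kappa$ as $t\to T_A$, and $T_A\to0$ as $A\to\infty$. Fix $A$ so large that $T_A\le1/(4k)$.

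Let $t<\min(T_A,T_+)$. By finite speed of propagation, $u=U$ for $r\le1-t$. For $r\ge\frac14$, the functions $Z_\pm:=r^{k+1/2}(U\pm u)$ satisfy
$$(\partial_t^2-\partial_r^2+16k^2)Z_\pm=V_\pm Z_\pm,\qquad Z_\pm(0)=0,\qquad\partial_tZ_\pm(0)\ge0 .$$
Here $V_\pm$ is the sum of $16k^2-(k^2-\frac14)r^{-2}$ and a difference quotient of the increasing function $z\mapsto|z|^{q-2}z$. So $V_\pm$ is nonnegative and locally bounded.

The fundamental solution of the operator on the left is $\frac12\mathsf J_0\big(4k\sqrt{t^2-r^2}\big)\mathbf 1_{|r|<t}$, where $\mathsf J_0$ is the Bessel function. It is nonnegative for $t\le1/(4k)$. Picard iteration therefore gives $Z_\pm\ge0$ for $r\ge\frac14+t$. Since $t\le\frac14$, we conclude that $|u|\le U$ for all $r$.

If $T_+<T_A$, then $u$ is bounded and has bounded support on $[0,T_+)$. This contradicts the blow-up criterion. If $T_+>T_A$, then $\|u(t)\|_{L^q}$ is bounded as $t\to T_A$, which contradicts $u=U$ for $r\le1-t$. So $T_+=T_A$, and the norm tends to infinity.

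Finally, $\sup_{r\ge T_+-t}|u(t,r)|=U(t)$, and thus $\mathfrak m(u)=\kappa$. ∎
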